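\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\setlist[itemize]{leftmargin=1.5em}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\Hp}{\bbR^2_+}
\newcommand{\Hb}{\overline{\bbR^2_+}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\rd}{\partial}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Rep}{\operatorname{Re}}
\newcommand{\Imp}{\operatorname{Im}}

\begin{document}

\title{Oblique shocks and generic singularity formation\\ for $\alpha$-SQG equations in the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that singularity formation is generic for the $\alpha$-SQG equations in the half-plane, for every $0<\alpha<1$. In each of the usual Sobolev and H\"older spaces of continuous decaying functions, an open and dense set of initial data produces a jump discontinuity on the boundary in finite time. This is also true within the cone of nonnegative data. The singularities are oblique shocks. We determine exactly which pairs of states can be joined by a steady straight front, and prove that every such pair, except at the threshold, is reached in finite time from an open set of data, with no symmetry assumption.
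\end{abstract}

\section{Introduction}

\subsection{Generalized SQG equations}

Let $\Hp=\{x_1>0\}$ and $0<\alpha<1$. We study
\begin{equation}\label{eq:SQG}\tag{$\alpha$-SQG}
\rd_t\theta+u\cdot\nabla\theta=0,\qquad u(t,x)=\int_{\Hp}K(x,y)\theta(t,y)\ud y,
\end{equation}
where, with $\tilde y=(-y_1,y_2)$,
\[
K=(\rd_{x_2}G,-\rd_{x_1}G),\qquad G(x,y)=\frac1\alpha\big(|x-y|^{-\alpha}-|x-\tilde y|^{-\alpha}\big).
\]
This is the normalization of Jeong, Kim and Yao \cite{JKY}. The endpoints $\alpha=0$ and $\alpha=1$ correspond to 2D Euler and SQG. The following is known about solutions with nonzero boundary values.

\begin{itemize}
\item Local theory: For $\alpha\le1/2$ and $\alpha\le\beta\le1-\alpha$, the equation is locally well-posed in the space $X^\beta_c$ of compactly supported functions with $\|f\|_{C^\beta}+\|x_1^{1-\beta}\rd_1f\|_{L^\infty}+\|\rd_2f\|_{L^\infty}<\infty$ \cite{JKY}. An equivalent result was obtained independently by Zlato\v s \cite{Zl}. For $\alpha>1/2$ it is ill-posed in these spaces.

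\item Singularities: Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} proved blow-up of patches for small $\alpha$, using the hyperbolic flow of \cite{KS}; see \cite{GP,MTXX,JZ} for extensions. Zlato\v s \cite{Zl} obtained blow-up from smooth data for all $\alpha\le1/2$, and notes that his estimates stop working near $\alpha=0.51$. These arguments use special data that are odd in $x_2$, and they do not identify the singularity. Self-similar profiles for an infinite-energy reduction are constructed in \cite{HQSW}.

\item Steady corners: Bai, Xue and Xue \cite{BXX} recently constructed traveling patches touching the boundary for all $0<\alpha<1$, and found their contact angle. Homogeneous steady states are studied in \cite{AGJ}.
\end{itemize}

Without a boundary, \cite{BXX} reports a recent singularity result of Silvestre for SQG on the torus. Here we ask whether singularities at a wall are exceptional or typical, whether they need symmetry or a change of sign, and what they look like.

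\subsection{Main Results}

For bounded $f$, set
\[
u[f](x)=\int_{\Hp}\big(K(x,y)-K(0,y)\big)f(y)\ud y .
\]
Since $K(0,y)$ is parallel to $e_2$, for integrable $f$ this differs from the Biot--Savart law by a constant multiple of $e_2$.

Let $\theta_0$ be a bounded Borel function. We call $\theta$ a \emph{weak solution} if, for a field $u=u[\theta]+b(t)e_2$ with $b$ locally bounded, there is a measure $\mathbb P$ on the integral curves $Z(t)\in\Hb$ of $u$ such that
\begin{equation}\label{eq:weak}
\int\varphi(Z(t))\ud\mathbb P=\int_{\Hp}\varphi\ud x,\qquad
\int\varphi(Z(t))\,\theta_0(Z(0))\ud\mathbb P=\int_{\Hp}\varphi\,\theta(t)\ud x
\end{equation}
for all $t$ and all $\varphi\in C_c(\Hb)$. These are superposition solutions in the sense of \cite{Br,Am}. They include every solution transported by a measure-preserving flow, in particular those of \cite{JKY,Zl}. They exist globally for all bounded continuous data (Lemma~\ref{lem:exist}). We do not need them to be unique.

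We say that $\theta(t)$ has a \emph{jump} at $z\in\rd\Hp$ if there are numbers $p<q$ and two open sectors with vertex $z$ such that, near $z$, $\theta(t)\le p$ a.e.\ in one and $\theta(t)\ge q$ a.e.\ in the other. Let $C_0$ denote the continuous functions on $\Hb$ that vanish at infinity.

\begin{maintheorem}\label{thm:generic}
Let $0<\alpha<1$. Let $Y$ be a normed space, continuously embedded in $C_0$, which contains $C_c^\infty(\Hb)$ and is invariant, together with its norm, under translations in $x_2$. There is an open and dense set $\mathcal O\subset Y$ such that, for each $\theta_0\in\mathcal O$, there is a finite time at which every weak solution has a jump on the boundary. Moreover, $\mathcal O\cap\{\theta_0\ge0\}$ is dense in $Y\cap\{\theta_0\ge0\}$.

More precisely, there are $c,C>0$ such that every ball of radius $\varepsilon$ in $Y$ contains a ball of radius $c\varepsilon$ of data whose solutions have a jump at time $C/\varepsilon$.
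\end{maintheorem}

Examples of $Y$ are $H^k(\Hp)$ for $k>1$, and $C^\infty_c(\Hb)$ with the norm of $C^k\cap W^{k,1}$. Taking $Y=X^\beta_c$ shows that, throughout the well-posedness range of \cite{JKY}, \emph{the unique local solution blows up in finite time for an open and dense set of data}.

\begin{remark}
Density is obtained by adding a small bump far away along the wall. We do not prove it for data supported in a fixed ball, or in bounded domains. For $\alpha>1/2$ we make no claim of local regularity: the theorem says that generic data have no global continuous weak solution. For any $\alpha$, a milder singularity may occur before the jump.
\end{remark}

We next describe the singularities. For $m,a\in\bbR$ define the wedge
\[
\Theta=\Theta_{m,a}=m+\sgn\xi,\qquad \xi=x_2-ax_1 .
\]
Since $\theta(t,x)\mapsto A\,\theta(A\ell^\alpha t,\ell x)$ is a symmetry, this covers all pairs of states $\theta_+>\theta_-$, with $m=(\theta_++\theta_-)/(\theta_+-\theta_-)$. Put
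\begin{equation}\label{eq:M}
M(a)=\frac{2}{A_0}\int_0^1\frac{a f(z)\ud z}{(1+a^2z^2)^{1+\alpha/2}},\qquad
f(z)=\Big(\frac2{1+z}\Big)^{1-\alpha}+\Big(\frac2{1-z}\Big)^{1-\alpha}-1,
\end{equation}
where $A_0=\int_\bbR(1+z^2)^{-1-\alpha/2}\ud z$.

\begin{maintheorem}\label{thm:polar}
The wedge $\Theta_{m,a}$ is stationary if and only if $m=M(a)$. The function $M$ is odd, and there is $a_*\in(0,\infty)$ such that $M'>0$ on $[0,a_*)$ and $M'<0$ on $(a_*,\infty)$. Also $M(+\infty)=2^{2-\alpha}-1$. Hence a stationary wedge exists if and only if $|m|\le m_*:=M(a_*)$, and $m_*>2^{2-\alpha}-1>1$.
\end{maintheorem}

Each $m$ with $|m|<m_*$ corresponds to exactly one slope with $|a|<a_*$. All these wedges form in finite time.

\begin{maintheorem}\label{thm:shock}
Let $0<\alpha<1$, $|a|<a_*$ and $m=M(a)$. For every $\varepsilon\in(0,1)$ there are $\omega,T>0$ with the following property. Suppose that $\theta_0=\vartheta_0+g_0$ is bounded, with
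\begin{equation}\label{eq:data}
|\vartheta_0-m|\le1,\qquad \vartheta_0=\Theta\ \text{ for }|\xi|>\omega,\qquad |g_0(x)|\le\omega(1+|x|)^{\alpha/2}.
\end{equation}
Then for every weak solution on $[0,T]$ there is $z\in\rd\Hp$ such that
\[
|\theta(T,z+x)-\Theta(x)|\le\varepsilon\qquad\text{for a.e. } x\in\Hp \text{ with } |x|<1,\ |\xi|>\varepsilon x_1 .
\]
\end{maintheorem}

Condition \eqref{eq:data} involves no derivatives, and it is satisfied by smooth compactly supported functions. By scaling it also gives a result with no smallness assumption.

\begin{corollary}\label{cor:all}
Let $m,a$ be as in Theorem~\ref{thm:shock}. Suppose that $|\theta_0-m|\le1$, and that $\theta_0-\Theta\to0$ as $|x|\to\infty$, uniformly on each cone $\{|\xi|\ge\tau|x|\}$, $\tau>0$. Then every global weak solution has a jump on the boundary at all sufficiently large times.
\end{corollary}

The picture resembles the shock polar of gas dynamics.
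\begin{itemize}
\item For $|m|<1$ the two states have opposite signs. The case $m=a=0$ is the geometry of \cite{KRYZ,Zl}, now without symmetry and for all $\alpha<1$.
\item For $1\le|m|<m_*$ the shock forms although $\theta$ does not change sign. The wedge with $m=1$ is the corner of the traveling patches in \cite{BXX}.
\item For $|m|>m_*$ there is no stationary wedge. For $2^{2-\alpha}-1<|m|<m_*$ there is a second one, with $|a|>a_*$, which Theorem~\ref{thm:shock} does not cover.
\end{itemize}

The proof shows that $\theta$ stays close to a translate of $\Theta$ at all scales $r\ge R(t)$, where $R(t)$ reaches zero in finite time. Closeness is measured by a localized first moment, the pseudomomentum, which tolerates arbitrary mixing inside the front. Such moments were used for vorticity in \cite{Dr,ISG}. Comparison with a shifted shock goes back to the relative entropy method for conservation laws \cite{Le}, and our last step is a barrier argument as in \cite{KS,KRYZ}. The pseudomomentum decays up to a compact quadratic form in the displacement of the front. To control that form we construct an eigenfunction of the adjoint linearized operator, and show that its dilates are complete when $M'(a)>0$. The construction solves a difference equation of the kind that defines Bernstein-gamma functions \cite{PS}, and completeness is a Wiener-type Tauberian argument.

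\subsection{Outline of the paper}

Section~\ref{sec:vel} contains velocity estimates and the proof of Theorem~\ref{thm:polar}. Section~\ref{sec:lin} treats the linearized front, and Section~\ref{sec:key} the two nonlinear estimates. Theorem~\ref{thm:shock} is proved in Section~\ref{sec:shock}, and its consequences in Section~\ref{sec:gen}. Existence of weak solutions is shown in Section~\ref{sec:exist}. Unless indicated otherwise, constants depend only on $\alpha$ and $a$.

\section{Estimates on the velocity}\label{sec:vel}

\subsection{H\"older bounds}

The field $u[f]$ is divergence free, and $u_1[f]=0$ on $\rd\Hp$. We have $u[f]=(\rd_2\psi[f],-\rd_1\psi[f])$, where
\[
\psi[f](x)=\int_{\Hp}\big(G(x,y)-x_1\rd_{x_1}G(0,y)\big)f(y)\ud y .
\]
By Taylor's formula, this kernel is $O(|x|^2|y|^{-2-\alpha})$ for $|y|\ge2|x|$.

\begin{lemma}\label{lem:vel}
Let $x,z\in\Hb$.
\begin{enumerate}[label=\rm(\roman*)]
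\item If $|f(y)|\le N(1+|y-z|)^\sigma$ with $\sigma\in\{0,\alpha/2\}$, then
$|u[f](x)-u[f](z)|\le CN|x-z|^{1-\alpha}(1+|x-z|)^\sigma$.
\item If $|f|\le2$, $\rho\ge|x-z|$, and $\int_{B(z,r)}|f|\le\delta r^2$ for all $r\ge\rho$, then
$|u[f](x)-u[f](z)|\le C\delta^{(1-\alpha)/2}\rho^{1-\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|K|\le C|x-y|^{-1-\alpha}$ and $|\nabla_xK|\le C|x-y|^{-2-\alpha}$. So for $\rho\ge|x-z|$ the difference is at most
\[
C\int_{B(z,2\rho)}\big(|x-y|^{-1-\alpha}+|z-y|^{-1-\alpha}\big)|f|\ud y+C\rho\int_{|y-z|>2\rho}|y-z|^{-2-\alpha}|f|\ud y .
\]
Taking $\rho=|x-z|$ gives (i). In (ii) we may assume $\delta\le2\pi$. The first integral is at most $C\|f\|_{L^1(B(z,2\rho))}^{(1-\alpha)/2}$ by rearrangement, and the second term is at most $C\delta\rho^{1-\alpha}$ by dyadic summation.
\end{proof}

\subsection{The velocity of a wedge}

For a vector $v$ write $v_\xi=v_2-av_1=v\cdot\nabla\xi$. Let $U=u[\Theta]$, which is homogeneous of degree $1-\alpha$, and let
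\[
P(\sigma,\tau)=\frac{\sigma}{(\sigma^2+\tau^2)^{1+\alpha/2}} .
\]

\begin{lemma}\label{lem:wedge}
For all $m,a\in\bbR$,
\begin{align}
U_1(x)&=2\int_0^\infty G(x,(s,as))\ud s\ \ge\ 0,\label{eq:U1}\\
U_\xi(x)&=\frac{2A_0}{1-\alpha}\big(m-M(a)\big)x_1^{1-\alpha}-4\int_0^\infty\!\!\int_0^\xi P\big(x_1+s,\,a(x_1-s)+\tau\big)\ud\tau\ud s.\label{eq:Uxi}
\end{align}
\end{lemma}

\begin{proof}
Since $K_1=-\rd_{y_2}G$, integration in $y_2$ gives \eqref{eq:U1}. Direct differentiation shows that
\[
K_\xi(x,y)=(\rd_{y_1}+a\rd_{y_2})G(x,y)-2P(x_1+y_1,x_2-y_2).
\]
The first term integrates to zero along each half-line parallel to $(1,a)$, because $G$ vanishes at both ends, and $\Theta$ is constant on such half-lines. Set $A(z)=\int_0^z(1+\tau^2)^{-1-\alpha/2}\ud\tau$. Integrating the second term in $y_2$, we get
\[
U_\xi(x)=-2\int_0^\infty\Big\{(x_1+s)^{-\alpha}\Big[mA_0+2A\Big(\frac{x_2-as}{x_1+s}\Big)\Big]-s^{-\alpha}\big[mA_0-2A(a)\big]\Big\}\ud s .
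\]
This gives the dependence on $\xi$ in \eqref{eq:Uxi}. By homogeneity it remains to evaluate $U_\xi(1,a)$. Using $\int_0^\infty(s^{-\alpha}-(1+s)^{-\alpha})\ud s=1/(1-\alpha)$ and the substitution $z=(1-s)/(1+s)$,
\[
U_\xi(1,a)=\frac{2mA_0-4A(a)}{1-\alpha}-4\cdot2^{1-\alpha}\int_{-1}^1(1+z)^{\alpha-2}\big(A(az)+A(a)\big)\ud z .
\]
An integration by parts turns this into
$\frac{1}{1-\alpha}\big(2mA_0-4\int_0^1f(z)\,aA'(az)\ud z\big)=\frac{2A_0}{1-\alpha}(m-M(a))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
The wedge is stationary exactly when $U_\xi=0$ on $\{\xi=0\}$, which means $m=M(a)$. A uniform translation cannot cancel a nonzero multiple of $x_1^{1-\alpha}$.

Let $k(y)=y(1+y^2)^{-1-\alpha/2}$. Clearly $M$ is odd and $M'(0)>0$. For $a>0$, differentiating \eqref{eq:M} and integrating by parts gives
\[
\frac{A_0\,aM'(a)}{2k(a)}=f(0)+\int_0^1f'(z)\Big[1-z\Big(\frac{1+a^2}{1+a^2z^2}\Big)^{1+\alpha/2}\Big]\ud z .
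\]
The power series of $f'$ has nonnegative coefficients, so $f'(z)\ge2^{2-\alpha}(1-\alpha)(2-\alpha)z$. The right side is therefore strictly decreasing in $a$. It is positive at $a=0$, and its limit as $a\to\infty$ is
\[
f(0)-\int_0^1f'(z)(z^{-1-\alpha}-1)\ud z\le2^{2-\alpha}-1-2^{1-\alpha}(2-\alpha)(1+\alpha)<0 .
\]
So it has a unique zero $a_*$. Finally, $M(a)=\frac2{A_0}\int_0^af(\tau/a)A'(\tau)\ud\tau\to f(0)=2^{2-\alpha}-1$.
\end{proof}

From now on we fix $|a|<a_*$ and $m=M(a)$. Thus $M'(a)>0$, and the first term in \eqref{eq:Uxi} vanishes.

\section{The linearized front}\label{sec:lin}

\subsection{The Mellin symbol}

Let $G_a(s,s')=G((s,as),(s',as'))$, and define
\[
\gamma(\lambda)=\int_0^\infty G_a(1,s)s^\lambda\ud s\quad(-2<\Rep\lambda<\alpha),\qquad \gamma_0=\gamma(0),\qquad q=1-\gamma/\gamma_0 .
\]
By \eqref{eq:U1}, $U_1(s,as)=2\gamma_0s^{1-\alpha}$. Formally, a small displacement $\xi=\eta(t,x_1)$ of the front obeys $\rd_t\eta=2\rd_s\big(\int G_a\eta\ud s'-\gamma_0s^{1-\alpha}\eta\big)$. We shall only use the adjoint of this operator.

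\begin{lemma}\label{lem:symbol}
The function $q$ extends meromorphically to $\alpha-2<\Rep\lambda<1+\alpha$. Its only pole there is a simple one at $\alpha$, and $q\to1$ uniformly as $|\Imp\lambda|\to\infty$. We have $0<\gamma<\gamma_0$ on $(\alpha-2,0)$. There is $\lambda_*\in(1,1+\alpha/2)$ such that the only zero of $q$ with $\alpha-2<\Rep\lambda\le\lambda_*$ is a simple one at $0$.
\end{lemma}

\begin{proof}
Choose $\phi$ with $\cos\phi=(a^2-1)/(a^2+1)$. For $0<s<1$,
\[
G_a(1,s)=\alpha^{-1}(1+a^2)^{-\alpha/2}\big((1-s)^{-\alpha}-|1-se^{i\phi}|^{-\alpha}\big)=\sum_{n\ge1}d_ns^n .
\]
Write $|1-se^{i\phi}|^{-\alpha}$ as a product of two binomial series. Its coefficients are then bounded in modulus by those for $\phi=0$. Hence $0\le d_n\le Cn^{\alpha-1}$, and also $d_1>0$. Since $G_a(1,s)=s^{-\alpha}G_a(1,1/s)$,
\begin{equation}\label{eq:series}
\gamma(\lambda)=\sum_{n\ge1}d_n\Big(\frac1{n+1+\lambda}+\frac1{n+\alpha-1-\lambda}\Big)=\sum_{n\ge1}\frac{(2n+\alpha)d_n}{(n+\alpha/2)^2-\mu^2},\qquad\mu=\lambda+1-\frac\alpha2 .
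\end{equation}
This gives the continuation, the pole and the limit. It also shows that $\gamma$ is nonreal when $\mu^2$ is nonreal, and that $\gamma$ has positive derivative with respect to real $\mu^2$ between poles. So $\gamma<\gamma_0$ when $\mu^2<(1-\alpha/2)^2$, $\gamma>\gamma_0$ for $0<\lambda<\alpha$, and $\gamma$ increases on $(\alpha,1+\alpha)$. It remains to prove $\gamma(1)<\gamma_0$.

Hold $m$ fixed and let $a$ vary. The function $\psi_a=\psi[\Theta_{m,a}]$ is homogeneous of degree $2-\alpha$, so \eqref{eq:Uxi} reads
\[
(2-\alpha)\psi_a(1,a)=\frac{2A_0}{1-\alpha}(M(a)-m).
\]
We differentiate this in $a$. Moving the evaluation point contributes $U_1(1,a)=2\gamma_0$. The kernel of $\psi$ is integrable along rays, and $\rd_{x_1}G(0,(s,as))=d_1s^{-1-\alpha}$. So moving the front contributes
\[
-2\int_0^\infty\big(G_a(1,s)-d_1s^{-1-\alpha}\big)s\ud s=-2\gamma(1),
\]
by \eqref{eq:series}. Therefore $(2-\alpha)(\gamma_0-\gamma(1))=\frac{A_0}{1-\alpha}M'(a)>0$.
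\end{proof}

\subsection{An adjoint eigenfunction}

\begin{lemma}\label{lem:Psi}
Let $\varpi=2\alpha\gamma_0$. There is a real function $\Psi\in C^\infty(0,\infty)$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item $|\Psi|\le C(1+s)^{-2-\alpha/2}$, \ $|\Psi'|\le Cs^{\alpha-1}(1+s)^{-2-3\alpha/2}$, \ and $\int_0^\infty\Psi=0$.
\item $\displaystyle\gamma_0s^{1-\alpha}\Psi'(s)-\int_0^\infty G_a(s,s')\Psi'(s')\ud s'=-\frac\varpi2\Psi(s)$.
\item If $\sup_{\rho\ge1}\rho^{-3}\int_0^\rho\eta^2<\infty$ and $\int_0^\infty\Psi(s/r)\eta(s)\ud s=0$ for all $r>0$, then $\eta$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We first solve $B(\lambda)=q(\lambda)B(\lambda-\alpha)$. Let $p(y)=e^yG_a(1,e^y)/\gamma_0$ and $\varrho=\sum_{k\ge1}p^{*k}/k\ge0$. By Lemma~\ref{lem:symbol},
\[
\int_\bbR e^{\lambda y}\varrho(y)\ud y=-\log q(\lambda)\qquad(\alpha-2<\Rep\lambda<0),
\]
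with absolute convergence. Hence
\[
B(\lambda)=\exp\Big(-\int_\bbR\frac{e^{\lambda y}-e^{-y}}{1-e^{-\alpha y}}\,\varrho(y)\ud y\Big)
\]
is holomorphic and nonzero for $-2<\Rep\lambda<0$, and satisfies the difference equation. For $|y|\le1$ the fraction is at most $C\min(|\lambda+1|,|y|^{-1})$. By dominated convergence, $|B|^{\pm1}=e^{o(|\Imp\lambda|)}$, locally uniformly in $\Rep\lambda$.

Extend $B$ to $\Rep\lambda<1+\alpha$ by the difference equation. It acquires a simple zero at $0$, which cancels the pole of $q$ at $\alpha$. So $B$ is holomorphic, has no other zero with $\Rep\lambda\le\lambda_*$, and obeys the same bounds at infinity.

Write $\widehat h(\lambda)=\int_0^\infty h(s)s^\lambda\ud s$, and define $\Psi$ by Mellin inversion from
\[
\widehat\Psi(\lambda)=\Gamma\Big(\frac{\lambda+1}\alpha\Big)B(\lambda),\qquad-1<\Rep\lambda<1+\alpha .
\]
By Stirling's formula, $|\widehat\Psi|=\exp\big(-(\frac\pi{2\alpha}+o(1))|\Imp\lambda|\big)$. Moving the contour to $\Rep\lambda=1+\alpha/2$ gives the bounds in (i) for large $s$. Moving it just past the poles at $-1$ and $-1-\alpha$ gives them for small $s$. Also $\int\Psi=\widehat\Psi(0)=0$.

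For $\alpha-1<\Rep\lambda<\alpha$, the Mellin transform of the left side of (ii) is
\[
-(\gamma_0-\gamma(\lambda))(\lambda+1-\alpha)\widehat\Psi(\lambda-\alpha)=-\alpha\gamma_0\widehat\Psi(\lambda).
\]
This proves (ii).

For (iii), define $\varphi$ and $k$ by $\widehat\varphi=\lambda e^{\lambda^2}$ and $\widehat k=\widehat\varphi/\widehat\Psi$. The quotient is holomorphic for $-1<\Rep\lambda\le\lambda_*$ and decays rapidly on vertical lines. Thus
\[
|k(r)|\le C\min(r^{-1/4},r^{-1-\lambda_*}),\qquad \varphi(s)=\int_0^\infty k(r)\Psi(s/r)\frac{\ud r}r .
\]
By (i), $\int|\Psi(s/r)\eta(s)|\ud s\le C_\eta(r^{1/2}+r^2)$. Since $\lambda_*>1$, Fubini's theorem applies and gives $\int\varphi\eta=0$. The same holds for all dilates of $\eta$. Now $s\varphi(s)$ is a multiple of the derivative of $e^{-y^2/4}$ at $y=\log s$. So the convolution of $\eta(e^y)$ with this Gaussian is constant. Convolution with a Gaussian is injective on functions whose local $L^2$ norms grow at most exponentially. Hence $\eta$ is constant.
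\end{proof}

\section{Key Lemmas}\label{sec:key}

The estimates of this section concern a fixed time. We use the coordinates $(s,\xi)=(x_1,x_2-ax_1)$, which preserve area. For a function $w$ with $0\le w\sgn\xi\le2$, put
\[
\eta(s)=\frac12\int w\ud\xi,\qquad F(s)=\int|w|\ud\xi,\qquad e(s)=\int\xi w\ud\xi .
\]
Since $|w|\le2$, we have $4\eta^2\le F^2\le8e$. For $0<\kappa\le1$, we call $w$ a \emph{$(\kappa,\delta)$-defect} if in addition
\[
w=0\ \text{ for }|\xi|>\kappa(1+s),\qquad\int_0^\rho e\ud s\le\delta\rho^3\ \text{ for all }\rho\ge1 .
\]
For such $w$ and $0<\tau\le1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:vel}(ii) give
\begin{equation}\label{eq:tails}
\int_0^\tau F\le C\sqrt{\tau\delta},\qquad\int_{1/\tau}^\infty Fs^{-2-\alpha/2}\le C\tau^{\alpha/2}\sqrt\delta,\qquad|u[w](x)|\le C\kappa^{\frac{1-\alpha}2}(1+|x|)^{1-\alpha}.
\end{equation}

\subsection{Moments of the front}

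The following quantity will be the time derivative of $\int\Psi\eta$:
\[
\mathcal M(w)=\frac12\int_{\Hp}\Psi'(x_1)\big(U_1-u_1[w]\big)w\ud x-\int_0^\infty\Psi(s)\,u_\xi[w](s,as)\ud s .
\]

\begin{lemma}\label{lem:mom}
For every $\varepsilon>0$ there is $\kappa>0$ such that, for all $\delta>0$, every $(\kappa,\delta)$-defect satisfies
\[
\Big|\mathcal M(w)+\varpi\int_0^\infty\Psi\eta\ud s\Big|\le\varepsilon\sqrt\delta .
\]
\end{lemma}

\begin{proof}
We have $u_\xi[w](s,as)=-\frac{\mathrm d}{\mathrm ds}\psi[w](s,as)$. Integrate by parts and use $\int s\Psi'=0$ to obtain
\[
\mathcal M(w)=\int_{\Hp}\Big(\tfrac12\Psi'U_1-H-\tfrac12\Psi'u_1[w]\Big)w\ud x,\qquad H(y)=\int_0^\infty\Psi'(s)G((s,as),y)\ud s .
\]
We claim that each of the three terms in the bracket is $O((1+x_1)^{-2-\alpha})$ on $\{|\xi|\le1+x_1\}$. For the first and third, this follows from Lemma~\ref{lem:Psi}(i) and $|U_1|+|u_1[w]|\le Cx_1^{1-\alpha}$, which is a case of Lemma~\ref{lem:vel}(i). The function $H$ is bounded because
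\[
0\le G(x,y)\le C\min\big(|x-y|^{-\alpha},\,y_1|x-y|^{-1-\alpha}\big).
\]
For large $y$, subtract $s\,\rd_{x_1}G(0,y)$ from the kernel, which does not change $H$. The range $|(s,as)|\le|y|/2$ then contributes at most $C|y|^{-2-\alpha}\int s^2|\Psi'|$. The remaining range contributes at most $Cy_1^{-2-3\alpha/2}$. This proves the claim.

By the claim and \eqref{eq:tails}, the regions $x_1<\tau$ and $x_1>1/\tau$ contribute at most $C\tau^{\alpha/2}\sqrt\delta$, both to $\mathcal M(w)$ and to $\int\Psi\eta$. Fix $\tau$ small. The function $\frac12\Psi'U_1-H$ is continuous in $\Hp$, and it equals $-\frac\varpi2\Psi$ on $\{\xi=0\}$ by Lemma~\ref{lem:Psi}(ii). So, on the part of the support of $w$ where $\tau\le x_1\le1/\tau$, the bracket differs from $-\frac\varpi2\Psi(x_1)$ by a quantity that tends to zero uniformly as $\kappa\to0$. Since $\int_0^{1/\tau}F\le C_\tau\sqrt\delta$, the lemma follows.
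\end{proof}

\subsection{Decay of the pseudomomentum}

Fix a smooth nonincreasing function $W$ with $W=1$ on $[0,1]$ and $W=0$ on $[2,\infty)$. The time derivative of $\int We$ will be
\[
\mathcal D(w)=\int_{\Hp}w\,\big(U-u[w]\big)\cdot\nabla\big(W(x_1)\xi\big)\ud x .
\]

\begin{lemma}\label{lem:diss}
There is $c_0>0$ such that for every $\varepsilon>0$ there are $L\ge1$ and $\kappa>0$ with the following property. If $w$ is a $(\kappa,\delta)$-defect with
\[
\int W\eta\ud s=0,\qquad\Big|\int\Psi(s/\rho)\eta(s)\ud s\Big|\le\frac{\rho^2\sqrt\delta}L\quad\text{for }\frac1L\le\rho\le L,
\]
then $\mathcal D(w)\le-c_0\int We\ud s+\varepsilon\delta$.
\end{lemma}

\begin{proof}
We split
\[
\mathcal D(w)=\int W'\xi w\,(U_1-u_1[w])+\int Ww\,U_\xi-\int Ww\,u_\xi[w]=:\mathcal D_1+\mathcal D_2+\mathcal D_3 .
\]
Since $W'\le0$, $\xi w\ge0$ and $U_1\ge0$, \eqref{eq:tails} gives $\mathcal D_1\le C\kappa^{(1-\alpha)/2}\delta$. By \eqref{eq:Uxi},
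\[
\mathcal D_2=-4\iint W(s)E(s,s')\ud s\ud s',\qquad E(s,s')=\int w(s,\xi)\int_0^\xi P\big(s+s',a(s-s')+\tau\big)\ud\tau\ud\xi\ge0 .
\]
For $s\le2$ and $1\le s'\le2$ we have $E(s,s')\ge c\,e(s)$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:D2}
\mathcal D_2\le-4\iint_{[0,1]^2}E\ud s\ud s'-c_0\int We\ud s .
\end{equation}

\medskip
\noindent\underline{Step 1: The corner.} As $\int Ww=0$, we may change $u_\xi[w]$ by a constant in $\mathcal D_3$. We use the kernel $K_\xi(x,y)-\mathbf 1_{y_1>3}K_\xi(0,y)$. Observe that
\[
-K_\xi(x,y)=P(x_1+y_1,x_2-y_2)+Q(x,y),\qquad Q(x,y)=-Q(y,x),\qquad|Q|\le C|x-y|^{-1-\alpha}.
\]
Symmetrizing in $x$ and $y$ on $\{x_1,y_1\le3\}$, we obtain
\begin{equation}\label{eq:D3}
\mathcal D_3=\iint_{x_1,y_1\le1}P(x_1+y_1,x_2-y_2)w(x)w(y)+\iint\Lambda(x,y)w(x)w(y).
\end{equation}
Here $\Lambda=0$ if $x_1,y_1\le1$. On the rest of $\{x_1,y_1\le3\}$,
\[
\Lambda=\tfrac12\big(W(x_1)+W(y_1)\big)P+\tfrac12\big(W(x_1)-W(y_1)\big)Q,\qquad\text{so that}\quad|\Lambda|\le C|x_1-y_1|^{-\alpha}.
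\]
Elsewhere $\Lambda=-W(x_1)(K_\xi(x,y)-K_\xi(0,y))$. This vanishes unless $x_1\le2$ and $y_1>3$, and it is $O(y_1^{-2-\alpha})$ for $x$ in the support of $w$.

For all $s,s'>0$ we have
\begin{equation}\label{eq:corner}
\iint P\big(s+s',a(s-s')+\xi-\xi'\big)w(s,\xi)w(s',\xi')\ud\xi\ud\xi'\le2E(s,s')+2E(s',s).
\end{equation}
Indeed, the integrand is nonpositive when $\xi\xi'<0$. When $\xi'$ lies between $0$ and $\xi$, use $|w(s',\xi')|\le2$ and substitute $\tau=\xi-\xi'$; this gives $2E(s,s')$. The remaining case is symmetric, because $P$ is even in its second argument. By \eqref{eq:corner}, the first terms of \eqref{eq:D2} and \eqref{eq:D3} have nonpositive sum. Therefore
\begin{equation}\label{eq:cacc}
\mathcal D(w)\le-c_0\int We\ud s+C\kappa^{(1-\alpha)/2}\delta+\iint\Lambda(x,y)w(x)w(y).
\end{equation}

\medskip
\noindent\underline{Step 2: The compact term.} Suppose that the lemma fails for some $\varepsilon$. Then there are counterexamples $w_n$ with parameters $\kappa=1/n$, $L=n$ and $\delta=\delta_n$. Along a subsequence, $\eta_n/\sqrt{\delta_n}$ converges weakly in $L^2_{\rm loc}([0,\infty))$ to some $\eta$ with $\int_0^\rho\eta^2\le2\rho^3$ for $\rho\ge1$. By \eqref{eq:tails} we can pass to the limit in the moment conditions. Lemma~\ref{lem:Psi}(iii) shows that $\eta$ is constant, and $\int W\eta=0$ then gives $\eta=0$.

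In the last term of \eqref{eq:cacc}, the pairs with $|x_1-y_1|<\tau$ contribute at most $C\tau^{1-\alpha}\delta_n$, by Young's inequality. The pairs with $y_1>1/\tau$ contribute at most $C\tau^{\alpha/2}\delta_n$, by \eqref{eq:tails}. On the remaining set $\Lambda$ is bounded and uniformly continuous in $(\xi,\xi')$. As $\kappa\to0$, its contribution is thus
\[
4\iint\Lambda_\tau(s,s')\eta_n(s)\eta_n(s')\ud s\ud s'+o(\delta_n),
\]
where $\Lambda_\tau$ is a fixed bounded kernel with compact support. This kernel defines a compact operator on $L^2$, so the integral is also $o(\delta_n)$. Letting $\tau\to0$, we see that the last term of \eqref{eq:cacc} is $o(\delta_n)$. This is a contradiction.
\end{proof}

\section{Shock formation}\label{sec:shock}

In this section we prove Theorem~\ref{thm:shock}. We shall choose small parameters in the order
\[
\kappa,\quad\delta,\quad\nu,\quad\omega,
\]
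each depending on the earlier ones, with $\kappa\le\varepsilon$. Set
\[
T=\frac1{\alpha\nu},\qquad R(t)=(1-\alpha\nu t)^{1/\alpha},\qquad\text{so that}\quad R'=-\nu R^{1-\alpha},\quad R(T)=0 .
\]
By Peano's theorem there is an integral curve of $u$ on the boundary starting at the origin. Passing to the frame that moves with it, we may assume $u=u[\theta]$. In particular $u(t,0)=0$. By \eqref{eq:weak}, $\theta$ is weak-$*$ continuous in time, so $u$ is continuous in $(t,x)$.

\medskip
\noindent\textbf{1. The remainder.} Define $\vartheta(t)$ and $g(t)$ from $\vartheta_0$ and $g_0$ by \eqref{eq:weak}, with the same measure $\mathbb P$. Then $\theta=\vartheta+g$, $|\vartheta-m|\le1$, and $\rd_t\vartheta+\nabla\cdot(u\vartheta)=0$ weakly, up to the boundary. Let $N(t)=\|(1+|x|)^{-\alpha/2}g(t)\|_{L^\infty}$. By Lemma~\ref{lem:vel}(i),
\begin{equation}\label{eq:speed}
|u(t,x)|\le C(1+N(t))(1+|x|)^{1-\alpha/2}.
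\end{equation}
So $(1+|Z|)^{\alpha/2}$ changes at rate at most $C(1+N)$ along integral curves. It follows that $N(t)\le\omega\big(1+C\int_0^t(1+N)\big)$. By Gr\"onwall's inequality,
\[
\bar N:=\sup_{[0,T]}N\le C_T\,\omega .
\]
Thus $\bar N$ is as small as we like once $T$ is fixed. Since the speed \eqref{eq:speed} is sublinear, $\vartheta(t)=\Theta$ for $|\xi|\ge C_T(1+x_1)$. This makes the integrals below convergent.

\medskip
\noindent\textbf{2. The functionals.} For $c\in\bbR$ set
\[
w_c=m+\sgn(\xi-c)-\vartheta,\qquad h(s)=\frac12\int w_0\ud\xi,\qquad e_c(s)=\int(\xi-c)w_c\ud\xi .
\]
Then $0\le w_c\sgn(\xi-c)\le2$ and $\frac12\int w_c\ud\xi=h-c$. Since $\rd_ce_c=-2(h-c)$, we have $e_c=e_h+(h-c)^2$, where $e_h\ge0$. With $W_r=W(\cdot/r)$, define
\[
c_r=\frac{\int W_rh}{\int W_r},\qquad J_r=\frac1{r^3}\int W_re_{c_r}=\min_c\frac1{r^3}\int W_re_c,\qquad I_r=\frac1{r^2}\int\Psi(s/r)h(s)\ud s .
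\]
For fixed $c$, the transport equation gives
\begin{equation}\label{eq:test}
\frac{\mathrm d}{\mathrm dt}\int\varphi\,w_c\ud x=\int w_c\,u\cdot\nabla\varphi\ud x+2\int_0^\infty(\varphi u_\xi)(s,as+c)\ud s .
\end{equation}
This applies to $\varphi=W_r(x_1)$ and $\varphi=W_r(x_1)(\xi-c)$. By approximation, using Lemma~\ref{lem:Psi}(i) and \eqref{eq:speed}, it applies to $\varphi=\Psi(x_1/r)$ as well. In particular $c_r$ and $J_r$ are $C^1$ in $(r,t)$. Also $\rd_rJ_r\ge-3J_r/r$, because $\rd_rW_r\ge0$.

For $z=(0,c)$ with $|c|\le2(1+r)$, put $\hat w(x)=w_c(z+rx)$. Scaling and Lemma~\ref{lem:vel}(i) give
\begin{equation}\label{eq:split}
u(z+rx)=u(z)+r^{1-\alpha}\big(U-u[\hat w]+v\big)(x),\qquad|v(x)|\le C\bar N(1+r)^{\alpha/2}(1+|x|)^{1-\alpha/2}.
\end{equation}
Note that $u(z)$ is parallel to $e_2$. Suppose that $\hat w$ is supported in $\{|\xi|\le1+x_1\}$. Then \eqref{eq:test} and \eqref{eq:split} yield
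\begin{align}
r^\alpha\rd_tI_r&=\mathcal M(\hat w)+O\big(\bar N(1+r)^{\alpha/2}\big),\label{eq:I}\\
r^\alpha\rd_tJ_r&=\mathcal D(\hat w)+O\big(\bar N(1+r)^{\alpha/2}\big)\qquad\text{if }c=c_r.\label{eq:J}
\end{align}
The constant $u(z)$ drops out of \eqref{eq:I} because $\int\Psi=0$, and out of \eqref{eq:J} because $\int W_rw_{c_r}=0$. There is no term with $\rd_tc_r$ in \eqref{eq:J}, since $c_r$ is the minimizer.

\medskip
\noindent\textbf{3. Bootstrap assumptions.} Write $c(t)=c_{R(t)}(t)$. Let $\mathcal Z_\pm$ be the set of all integral curves of $u$ with $\pm\xi(Z(0))\le\omega$. Assume that, for $0\le t\le t_1<T$,
\begin{align}
\pm\big(\xi(Z(t))-c(t)\big)&\le\kappa\big(Z_1(t)+R(t)\big)&&\text{for all }Z\in\mathcal Z_\pm,\label{eq:H1}\\
J_r(t)&\le\delta&&\text{for all }r\ge R(t).\label{eq:H2}
\end{align}
At $t=0$ we have
\begin{equation}\label{eq:init}
|h|\le\omega,\qquad|c(0)|\le\omega,\qquad J_r\le4\omega^2/r^2,\qquad|I_r|\le C\omega/r,
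\end{equation}
so both assumptions hold initially. We will improve $\kappa$ to $\kappa/2$ and $\delta$ to $\delta/2$.

A curve that violates \eqref{eq:H1} for one sign does not belong to the corresponding $\mathcal Z_\pm$, so it started where $\vartheta_0=m\pm1$. Hence
\begin{equation}\label{eq:supp}
w_{c(t)}=0\qquad\text{for }|\xi-c(t)|>\kappa(x_1+R).
\end{equation}
The constant curve $Z=0$ belongs to both sets, so $|c(t)|\le\kappa R(t)$.

By \eqref{eq:H2}, $\int_0^r(h-c_r)^2\le\int_0^re_{c_r}\le\delta r^3$ for $r\ge R$. Comparing neighbouring dyadic scales and summing, we get
\begin{equation}\label{eq:growth}
|c_r-c_{r'}|\le C\sqrt\delta\,r',\qquad\int_0^{r'}e_{c_r}\le C_1\delta r'^3\qquad(R\le r\le r'),
\end{equation}
where $C_1\ge1$ depends on none of the parameters. We take $\delta$ so small that $|c_r-c(t)|\le\kappa r$ for $r\ge R$.

Apply Lemma~\ref{lem:diss} with tolerance $c_0/(4C_1)$. This fixes $L$ and an aperture, which we require to be at least $2\kappa$. We also require $2L\kappa\le1$, and that Lemma~\ref{lem:mom} hold for the aperture $2L\kappa$ with tolerance $\varpi(4L)^{-1}(8L^3C_1)^{-1/2}$. This fixes $\kappa$.

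\medskip
\noindent\textbf{4. The moments.} We claim that
\begin{equation}\label{eq:moments}
|I_r(t)|\le\sqrt\delta/L\qquad\text{whenever }r\ge R(t)/L .
\end{equation}
Fix $r$, and let $t_r$ be the first time at which $R\le2Lr$. For $t\in[t_r,t_1]$, rescale by $r$ around $(0,c(t))$. By \eqref{eq:supp} and \eqref{eq:growth}, $\hat w$ is a $(2L\kappa,8L^3C_1\delta)$-defect. Hence $|I_r|\le C_L\sqrt\delta$, and Lemma~\ref{lem:mom} and \eqref{eq:I} give
\[
|r^\alpha\rd_tI_r+\varpi I_r|\le\frac{\varpi\sqrt\delta}{4L}+C\bar N(1+r)^{\alpha/2}.
\]
We integrate this. For the last term we use the damping when $r\le1$, and the bound $t\le T$ when $r\ge1$. The result is
\[
|I_r(t)|\le e^{-\varpi(t-t_r)/r^\alpha}|I_r(t_r)|+\frac{\sqrt\delta}{4L}+C\bar N(1+T).
\]
If $t_r=0$, the first term is at most $CL\omega$ by \eqref{eq:init}. If $t_r>0$ and $R(t)\le Lr$, then $t-t_r\ge(2^\alpha-1)(Lr)^\alpha/(\alpha\nu)$, and the first term is at most $C_L\sqrt\delta\,e^{-1/(C\nu)}$. Choosing $\nu$ and then $\omega$ small proves \eqref{eq:moments}.

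\medskip
\noindent\textbf{5. The pseudomomentum.} For $r\ge R(t)$, rescale by $r$ around $(0,c_r)$. Now $\hat w$ is a $(2\kappa,C_1\delta)$-defect. Its displacement $\hat\eta$ satisfies $\int W\hat\eta=0$ and $\int\Psi(s/\rho)\hat\eta\ud s=\rho^2I_{r\rho}$. By \eqref{eq:moments}, Lemma~\ref{lem:diss} applies, and \eqref{eq:J} becomes
\[
r^\alpha\rd_tJ_r\le-c_0J_r+\frac{c_0\delta}4+C\bar N(1+r)^{\alpha/2}.
\]
Given $r>0$, let $\rho(t)=\max(r,R(t))$ and $y(t)=J_{\rho(t)}(t)$. If $3\nu\le c_0/8$, then $\rd_rJ_r\ge-3J_r/r$ and \eqref{eq:H2} give
\[
\rho^\alpha y'\le-c_0y+\frac{3c_0\delta}8+C\bar N(1+\rho)^{\alpha/2}.
\]
Thus $y\le4\omega^2+\frac38\delta+C\bar N(1+T)\le\delta/2$ for small $\omega$. This improves \eqref{eq:H2}.

\medskip
\noindent\textbf{6. The barrier.} Let $z=(0,c(t))$. By \eqref{eq:growth}, $\int_{x_1\le r}|w_{c(t)}|\le C\sqrt\delta\,r^2$ for $r\ge R$. Put $\rho=x_1+R$. For $|\xi-c(t)|\le\kappa\rho$, Lemma~\ref{lem:vel} gives
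\begin{equation}\label{eq:err}
|u(x)-u(z)-U(x-z)|\le C\delta^{\frac{1-\alpha}4}\rho^{1-\alpha}+C\bar N(\rho^{1-\alpha}+\rho).
\end{equation}
At $r=R(t)$, \eqref{eq:test} shows that
\[
\Big(\int W_r\Big)\rd_tc_r=\int W_r\,u_\xi(s,as+c(t))\ud s+\frac12\int W_r'\,u_1w_{c(t)}\ud x .
\]
In the first integral we use \eqref{eq:err} and the fact that $U_\xi=0$ on the ray. The second integral is $O(\sqrt\delta R^{2-\alpha})$, since $|u_1|\le CR^{1-\alpha}$ on its support. Moreover $|\rd_rc_r|=|\int\rd_rW_r\,(h-c_r)|/\int W_r\le C\sqrt\delta$. Hence
\begin{equation}\label{eq:center}
|c'(t)-u_2(z)|\le C\big(\delta^{\frac{1-\alpha}4}+\bar N\big)R^{1-\alpha}.
\end{equation}

Let $\kappa(t)=\frac\kappa4(1+t/T)\le\kappa/2$. For $Z\in\mathcal Z_+$ consider
\[
D(t)=\xi(Z(t))-c(t)-\kappa(t)\big(Z_1(t)+R(t)\big).
\]
By \eqref{eq:init}, $D(0)<0$ if $\omega<\kappa/8$. Suppose that $D(t)=0$, and let $\rho=Z_1+R$. Keeping only $\rho\le s\le2\rho$ in \eqref{eq:Uxi}, we find $U_\xi(Z-z)\le-c_1\kappa\rho^{1-\alpha}$ for a constant $c_1>0$. Also $U_1\ge0$. With \eqref{eq:err} and \eqref{eq:center}, this gives
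\[
D'(t)\le\Big(-c_1\kappa+C\delta^{\frac{1-\alpha}4}+\nu+C\bar N\Big)\rho^{1-\alpha}+\Big(C\bar N-\frac\kappa{4T}\Big)\rho .
\]
The right side is negative when $\delta$, $\nu$ and $\omega$ are small, chosen in this order. So $D$ stays negative. The argument for $\mathcal Z_-$ is the same, because $U_\xi$ has the sign of $-\xi$. This improves \eqref{eq:H1}.

\medskip
\noindent\textbf{7. Conclusion.} The improved bounds allow us to increase $t_1$. Indeed, on compact subintervals of $[0,T)$, \eqref{eq:speed} shows that the ratio $(\xi(Z)-c)/(Z_1+R)$ has uniformly bounded derivative as long as it lies in $[-1,1]$. So \eqref{eq:H1} persists for a short time. Under \eqref{eq:H1} we have $|c_r-c(t)|\le C\kappa r$, and \eqref{eq:test} and \eqref{eq:split} give $|\rd_tJ_r|\le Cr^{-\alpha}(1+r)^{\alpha/2}$ for $r\ge R$. So \eqref{eq:H2} persists as well. Both assumptions therefore hold on $[0,T)$.

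Let $t\to T$ in \eqref{eq:H1}. Since $|c|\le\kappa R\to0$, we get $\pm\xi(Z(T))\le\kappa Z_1(T)$ for all $Z\in\mathcal Z_\pm$. As in \eqref{eq:supp}, it follows that $\vartheta(T)=\Theta$ for $|\xi|>\kappa x_1$. Finally, $|g(T)|\le2\bar N\le\varepsilon$ for $|x|<1$ if $\omega$ is small. Returning to the original frame completes the proof of Theorem~\ref{thm:shock}. \qed

\section{Proof of genericity}\label{sec:gen}

Let $\omega$ and $T$ be given by Theorem~\ref{thm:shock} with $\varepsilon=1/2$, so that its conclusion is a jump. Choose $\ell_0$ with $(1+\ell_0)^{\alpha/2}\ge8/\omega$.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Take $m=1$, which is allowed by Theorem~\ref{thm:polar}. Then $\Theta$ takes the values $0$ and $2$. Fix $\chi\in C_c^\infty(\Hb)$ with $0\le\chi\le2$ and $\chi=\Theta$ on $\{|\xi|>\omega,\ |x|\le\ell_0\}$. Let $\vartheta_0$ equal $\chi$ for $|\xi|\le\omega$, and $\Theta$ elsewhere. Then $|\chi-\vartheta_0|\le\frac\omega4(1+|x|)^{\alpha/2}$.

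Let $\bar\theta\in Y$ and $A>0$. Since $\bar\theta\in C_0$, for all large $b$ we have
\[
|\bar\theta(x+be_2)|\le\tfrac14A\omega(1+|x|)^{\alpha/2}\qquad\text{on }\Hb .
\]
Fix such a $b$, and let $\theta_0$ be any function with
\begin{equation}\label{eq:ball}
\|\theta_0-\bar\theta-A\chi(\cdot-be_2)\|_{L^\infty}<A\omega/2 .
\end{equation}
Then $A^{-1}\theta_0(\cdot+be_2)$ satisfies \eqref{eq:data}. By scaling, every weak solution with datum $\theta_0$ has a jump at time $T/A$.

Let $\mathcal O$ be the union of the sets \eqref{eq:ball} in $Y$, over all $\bar\theta$, $A$ and admissible $b$. It is open because $Y$ embeds in $C_0$. The center of \eqref{eq:ball} lies at distance $A\|\chi\|_Y$ from $\bar\theta$, and it is nonnegative if $\bar\theta$ is. This proves both density statements. Taking $A=\varepsilon/(2\|\chi\|_Y)$ gives the quantitative statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
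For all large $\ell$, the hypothesis gives $|\theta_0(\ell x)-\Theta(x)|\le\omega$ on $\{|\xi|>\omega,\ |x|\le\ell_0\}$. For $|x|>\ell_0$ the same difference is at most $2\le\omega(1+|x|)^{\alpha/2}$. So $\theta_0(\ell\,\cdot)$ satisfies \eqref{eq:data}, with $\vartheta_0=\theta_0(\ell\,\cdot)$ in the strip $|\xi|\le\omega$. Hence $\theta$ has a jump at time $\ell^\alpha T$ for all large $\ell$.
\end{proof}

\section{Existence of weak solutions}\label{sec:exist}

\begin{lemma}\label{lem:exist}
Every bounded continuous $\theta_0$ has a weak solution on $[0,\infty)$.
\end{lemma}

\begin{proof}
Multiply $\theta_0$ by cutoffs $0\le\chi_n\le1$ that exhaust $\Hb$, and replace $|\cdot|^{-\alpha}$ in $G$ by $(|\cdot|^2+n^{-2})^{-\alpha/2}$. The resulting kernel $K_n$ is bounded and Lipschitz. Picard iteration gives a global solution $\theta^n$, transported by a measure-preserving flow. Let $\mathbb P^n$ be the image of Lebesgue measure under the map from a point to its trajectory. We work in the frame of the boundary particle that starts at the origin.

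Lemma~\ref{lem:vel}(i) holds uniformly in $n$. So all $\mathbb P^n$ are carried by the set of curves with $|Z'|\le C\|\theta_0\|_{L^\infty}|Z|^{1-\alpha}$. By Arzel\`a--Ascoli, each map $Z\mapsto Z(t)$ is proper on this set, for the topology of locally uniform convergence. A subsequence of $\mathbb P^n$ therefore converges vaguely to a measure $\mathbb P$. It satisfies \eqref{eq:weak}, where $\theta(t)$ is the weak-$*$ limit of $\theta^n(t)$.

For each $x$, $K_n(x,\cdot)-K_n(0,\cdot)$ converges in $L^1$ to $K(x,\cdot)-K(0,\cdot)$. By the uniform H\"older bound, $u^n(t)\to u(t):=u[\theta(t)]$ locally uniformly, for each $t$. The continuous functional $|Z(t)-Z(0)-\int_0^tu(\tau,Z(\tau))\ud\tau|$ thus has $\mathbb P^n$-integral tending to zero on compact sets of curves. Hence $\mathbb P$ is carried by integral curves of $u$. If $\theta_0$ is integrable, a time-dependent translation in $x_2$ restores the Biot--Savart law of \eqref{eq:SQG}.
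\end{proof}

\end{document}
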